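# An unconditional improvement of Weyl's bound for cubic sums at quadratic irrationals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\sum_{n\le N}e(\alpha n^3+\gamma n)\ll_{\alpha,\varepsilon}N^{339/476+\varepsilon}$ for every real quadratic irrational $\alpha$, uniformly in $\gamma$. The previous exponents were $3/4$ unconditionally and $5/7=340/476$ under the $abc$-conjecture.

## 1. Introduction

Write $e(x)=\exp(2\pi ix)$. For a real algebraic irrational $\alpha$, Weyl's method [We] and Roth's theorem give
$$\sum_{n\le N}e(\alpha n^3)\ll_{\alpha,\varepsilon}N^{3/4+\varepsilon}.$$
Heath-Brown [HB1] reduced the exponent to $5/7$ for quadratic irrationals, assuming the $abc$-conjecture. To my knowledge these are still the best unconditional and conditional results; see the accounts in [HB2, §1] and [FG, §1]. We remove the hypothesis and also lower the exponent.

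**Theorem 1.** *Let $\alpha$ be a real quadratic irrational and let $\varepsilon>0$. Then, uniformly in $\gamma\in\mathbb R$,*
$$\sum_{n\le N}e(\alpha n^3+\gamma n)\ll_{\alpha,\varepsilon}N^{339/476+\varepsilon}.$$

Here $339/476=5/7-1/476=0.7121\ldots$. Theorem 1 follows from an estimate for smooth moduli which has no square-freeness condition.

**Theorem 2.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that $(a,q)=1$, that $q\le N^{3/2}$, and that every prime power dividing $q$ is at most $N^\delta$. Then, for every $\gamma\in\mathbb R$ and every set $I$ of at most $N$ consecutive integers,*
$$\sum_{n\in I}e\Big(\frac{an^3}{q}+\gamma n\Big)\ll_\varepsilon N^\varepsilon\big(Nq^{-1/3}+N^{339/476}\big).$$

### Method and credit

The strategy is Heath-Brown's, building on Ringrose [Ri]. One approximates $\alpha$ by a fraction with smooth denominator and applies the $q$-analogue of van der Corput's method. The $abc$-conjecture enters [HB1] because the final complete sums are bounded there only for square-free moduli.

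For square-free moduli, the method was extended to trace functions by Polymath [Po], and to a theory of exponent pairs by Wu and Xi [WX]. For powers of a fixed prime, exponent pairs for monomial phases are due to Milićević [Mi]. We use ideas from all three works. Mangerel [Ma] treats smooth moduli that are not square-free in another problem, with weaker bounds at prime powers than at primes.

Our exponent is the one predicted by the classical pair $B(A^2B)^3(0,1)=(\frac{75}{238},\frac{132}{238})$. The new point is that this process can be carried out with no loss, whatever the exponents of the primes in $q$. Three observations make this possible.

1. Modulo $p^2$, degenerate stationary points are harmless. It is enough to follow a plane curve through the process.
2. Modulo higher powers of $p$, a shift divisible by $p$ acts as a derivative. A monomial phase then stays monomial, and has no degenerate stationary point among the units.
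3. If the factors of the modulus are allowed to share primes, they can be given their optimal sizes in such a way that one of the first two observations always applies (Lemma 3).

## 2. Three general lemmas

For $F:\mathbb Z\to\mathbb C$ and $X\ge1$, put
$$\|F\|_X=\sup_{I,\gamma}\Big|\sum_{n\in I}F(n)e(\gamma n)\Big|,\qquad \Delta_dF(n)=F(n+d)\overline{F(n)},$$
where $\gamma\in\mathbb R$ and $I$ runs over sets of at most $X$ consecutive integers. For a function modulo $Q$, put
$$\widehat F(y)=Q^{-1/2}\sum_{x\bmod Q}F(x)e(-xy/Q).$$
If $F=\prod_{p^\nu\|Q}F_p$, with $F_p$ a function modulo $p^\nu$, then
$$\widehat F(y)=\prod_{p\mid Q}\widehat{F_p}(\lambda_py),\qquad \lambda_p\,Q/p^\nu\equiv1\pmod{p^\nu}.\tag{1}$$

**Lemma 1 ($A$-process).** *If $|V|,|F|\le1$ and $V$ has period $r$, then*
$$\|VF\|_X^2\le rX+2r\sum_{1\le h\le X/r}\|\Delta_{hr}F\|_X.$$

*Proof.* Split the sum into residue classes modulo $r$, apply Cauchy's inequality to the sum over the classes, and expand the square. ∎

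**Lemma 2 ($B$-process).** *If $F$ is a function modulo $Q$ and $Y=\max(1,Q/X)$, then*
$$\|F\|_X\ll XQ^{-1/2}\log(2Q)\,\|\widehat F\|_Y.$$

*Proof.* By Fourier inversion,
$$\sum_{n\in I}F(n)e(\gamma n)=Q^{-1/2}\sum_y\widehat F(y)\sum_{n\in I}e(n\theta),\qquad\theta=\gamma+y/Q,$$
where we let $y$ run over the integers with $-1/2<\theta\le1/2$. Divide these into blocks $jY\le Q\theta<(j+1)Y$.

The blocks $j=-1,0$ contribute $O(X\|\widehat F\|_Y)$ to the double sum, as we see by summing over $y$ first. On any other block, write the inner sum as $(e(A\theta)-e(B\theta))/(2i\sin\pi\theta)$, with $A,B$ depending only on $I$. The function $1/\sin\pi\theta$ is monotone on the block and is $O(X/|j|)$. Partial summation bounds the contribution by $O(X|j|^{-1}\|\widehat F\|_Y)$. Now sum over $j$. ∎

Call a factorization $Q=r_1r_2s$ **admissible** if, for every $p^\nu\|Q$, the triple $(v_p(r_1),v_p(r_2),v_p(s))$ is $(\nu,0,0)$, or $(0,\nu,0)$, or of one of the following types:

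- **Type I:** $(0,0,\nu)$, with $\nu\in\{1,2\}$.
- **Type II:** $(\nu-2,0,2)$ or $(0,\nu-2,2)$, with $\nu\in\{3,4\}$.
- **Type III:** $(1,1,\nu-2)$, with $\nu\ge5$.

**Lemma 3.** *Let $\rho_1+\rho_2+\sigma=1$, where $0<\sigma\le1/2$ and $\rho_1,\rho_2\ge\sigma/3$. If every prime power dividing $Q$ is at most $N^\delta$, then there is an admissible factorization with*
$$r_1\le N^{3\delta}Q^{\rho_1},\qquad r_2\le Q^{\rho_2},\qquad N^{-3\delta}Q^\sigma\le s\le Q^\sigma.$$

*Proof.* We first show that $\nu(\rho_1,\rho_2,\sigma)$ lies in the convex hull of the triples allowed for the exponent $\nu$. This is clear for $\nu\le2$. For $\nu=3,4$ the hull consists of all non-negative triples with sum $\nu$ and last entry at most $2$, and we have $\nu\sigma\le2$. For $\nu\ge5$, give $(1,1,\nu-2)$, $(\nu,0,0)$ and $(0,\nu,0)$ the respective weights
$$\frac{\sigma\nu}{\nu-2},\qquad\rho_1-\frac{\sigma}{\nu-2},\qquad\rho_2-\frac{\sigma}{\nu-2}.$$
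These are non-negative, have sum $1$, and produce the required point.

For $p^\nu\|Q$, let $V_p\subset\mathbb R^3$ be the set of allowed triples multiplied by $\log p$. We have shown that $(\rho_1,\rho_2,\sigma)\log Q$ is a sum of one point from the convex hull of each $V_p$. By the Shapley–Folkman lemma [St], these points can be chosen so that all but at most three lie in the sets $V_p$ themselves. Use the triple $(\nu,0,0)$ at the exceptional primes. This increases $\log r_1$, and decreases $\log r_2$ and $\log s$, each by at most $3\delta\log N$. ∎

## 3. Local functions

In §§3–5, $p$ is a prime and $k=\overline{\mathbb F}_p$. We shall define classes of functions modulo $p^\nu$, and we call $\nu$ the *level*.

Each function comes with a *complexity*. In these sections, "bounded" and $O(1)$ mean bounded in terms of the complexity of the input alone, independently of $p$ and $\nu$. We always assume that $p$ is large in terms of that complexity. A *bounded combination* is a linear combination of $O(1)$ functions with coefficients $O(1)$.

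### 3.1 Level one

A *sheaf* means a middle-extension $\overline{\mathbb Q}_\ell$-sheaf on $\mathbb A^1_{\mathbb F_p}$, pure of weight $0$. Here $\ell\ne p$, and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ is fixed. The complexity of a sheaf is the sum of its rank, its number of singularities and its Swan conductors. Isomorphisms, constituents and irreducibility are geometric unless stated otherwise.

We write $t_{\mathcal F}$ for the trace function, $\mathcal F_b$ for the pull-back by $x\mapsto x+b$, and $\mathcal L(T)$ for the Artin–Schreier sheaf of a polynomial $T$. An irreducible sheaf is *Fourier* if it is not isomorphic to $\mathcal L(bx)$ for any $b\in k$. We use the following published results.

**(S1)** A sheaf is geometrically semisimple, and $|t_{\mathcal F}|\le\operatorname{rank}\mathcal F$. At lisse points, $\overline{t_{\mathcal F}}=t_{\mathcal F^\vee}$. See [De, 1.8.1 and 3.4.1].

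**(S2)** An irreducible Fourier sheaf $\mathcal F$ has a normalized Fourier transform $\widehat{\mathcal F}$. This is an irreducible Fourier sheaf of bounded complexity, with trace function $-\widehat{t_{\mathcal F}}$. The transform of $\widehat{\mathcal F}$ is $[x\mapsto-x]^*\mathcal F$, and that of $\mathcal F_d$ is $\widehat{\mathcal F}\otimes\mathcal L(dx)$. Moreover, $\widehat{\mathcal F}$ is lisse at $b$ if and only if all breaks of $\mathcal F\otimes\mathcal L(-bx)$ at $\infty$ are at least $1$. The geometric assertions hold equally over finite extensions of $\mathbb F_p$. See [La], [Ka2, §7.3] and [FKM1, Proposition 8.2].

**(S3)** For $a\in\mathbb F_p^\times$ and $p$ large, the *Airy sheaf* $\mathcal A=\widehat{\mathcal L(ax^3)}$ is lisse of rank $2$ on $\mathbb A^1$, with geometric monodromy group $\mathrm{SL}_2$ [Ka1]. By stationary phase [La, Fu], the wild inertia group at $\infty$ acts through the two characters $\mathcal L(\pm\kappa x^{3/2})$, for some $\kappa\in k^\times$.

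**(S4)** Suppose that $n$ lisse sheaves of rank $2$ each have geometric monodromy group $\mathrm{SL}_2$, and that no two are isomorphic up to a rank-one twist. Then their direct sum has geometric monodromy group $\mathrm{SL}_2^n$. This is the Goursat–Kolchin–Ribet criterion [Ka2, §1.8].

### 3.2 Higher levels

A **wave of level $\nu\ge2$** is a function on $\mathbb Z_p$ of the form
$$F(x)=c(x)\,e(\phi(x)/p^\nu).$$
Here $c$ has period $p$ and $|c|\le1$. On each disc $x_0+p\mathbb Z_p$, the phase is given by a power series $\phi(x_0+z)\in\mathbb Z_p[[z]]$. The series on different discs need not be related. A wave has period $p^\nu$, and the reduction of each series modulo $p$ does not depend on the choice of centre in the disc. A disc is *active* if $c\ne0$ on it.

**Monomial waves.** Let $\mu=u/v\ne0$ be in lowest terms. A wave is *monomial of exponent $\mu$* if its active discs consist of units and there is $\lambda\in\mathbb F_p^\times$ such that, on every active disc,
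$$\phi'(x_0+z)^v=\lambda(x_0+z)^u\quad\text{in }\mathbb F_p[[z]].\tag{2}$$
Its complexity is $|u|+|v|$. Logarithmic differentiation gives the congruence of power series
$$\phi''\equiv\mu\,\phi'/x\pmod p.\tag{3}$$
In particular, $\phi'$ and $\phi''$ are units on active discs.

**Waves attached to algebraic functions.** Let $g$ be algebraic over $k(x)$, with irreducible equation $P(x,g)=0$, where $P\in k[x,y]$. A wave of level $2$ is *attached to $g$* if $P(x_0,\phi'(x_0))=0$ in $k$ on every active disc. Its complexity is $\deg P$.

We say that $g$ has a *finite pole* if it has a pole at a place of $k(x,g)$ where $x$ is finite. Equivalently, $g$ is not integral over $k[x]$.

### 3.3 The classes

Each row of the following table defines a class. Its members are the trace functions of the indicated irreducible sheaves at level $1$, the waves attached to the indicated $g$ at level $2$, and the monomial waves of the indicated exponent at levels $\nu\ge3$. The constants $a$ and $\lambda$ are non-zero.

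| Class | Level $1$ | Level $2$ | Exponent |
|---|---|---|---|
| $\mathcal D_0$ | $\mathcal L(ax^3)$ | $g=\lambda x^2$ | $2$ |
| $\mathcal C_1$ | an Airy sheaf | $g^2=\lambda x$ | $1/2$ |
| $\mathcal D_1$ | Fourier, with a break $<1$ at $\infty$ | non-constant, finite at some place above $\infty$ | $-3/2$ |
| $\mathcal C_2$ | not lisse on $\mathbb A^1$ | has a finite pole | $-2/3$ |
| $\mathcal D_2$ | not lisse on $\mathbb A^1$ | has a finite pole | $-8/3$ |
| $\mathcal C_3$ | not $\mathcal L(T)$ with $T\in k[x]$, $\deg T\le3$ | not a polynomial of degree $\le2$ | $-3/8$ |
| $\mathcal D_3$ | Fourier | non-constant | $-19/8$ |

Finally, $\mathcal C_4$ consists of all bounded functions modulo $p^\nu$.

Every class is stable under $F(x)\mapsto F(\lambda x)$ for units $\lambda$. Also, by (2), *a monomial wave of level $2$ with the exponent of a given row belongs to the class of that row.*

## 4. Fourier transforms of local functions

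**Lemma 4.** *If $F$ belongs to a class in the table, then $\widehat F$ is bounded. If $F\in\mathcal D_i$ with $0\le i\le3$, then $\widehat F$ is a bounded combination of members of $\mathcal C_{i+1}$ of the same level and of bounded complexity.*

*Proof.* **Level 1.** Every sheaf in the table is Fourier, so boundedness follows from (S1) and (S2). The cases $i=0$ and $i=3$ hold by definition. If $i=1$, then $\widehat{\mathcal F}$ is not lisse at $0$, by (S2).

If $i=2$, suppose that $\widehat{\mathcal F}\cong\mathcal L(T)$ with $\deg T\le3$. Since $\widehat{\mathcal F}$ is Fourier, $\deg T\ge2$. Applying (S2) to $\mathcal L(T)$ then shows that $\mathcal F$ is lisse on $\mathbb A^1$, a contradiction.

**Level 2.** Writing $x=x_0+pt$ and summing over $t$ gives
$$\widehat F(y)=\sum_{\substack{0\le x_0<p\\ \phi'(x_0)\equiv y\ (p)}}c(x_0)\,e\Big(\frac{\phi(x_0)-x_0y}{p^2}\Big).$$
In every row $g$ is non-constant, so $P(x,y_0)$ is a non-zero polynomial in $x$ for each $y_0\in k$. Hence at most $\deg P$ active discs contribute for each class of $y$ modulo $p$.

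Enumerate these discs for each class. The $j$-th terms, taken to be zero where there is none, form a wave in $y$ whose phase has derivative $-x_0$. This wave is attached to the algebraic function with equation $P(-y,x)=0$. Thus the two coordinates are interchanged, up to sign.

The case $i=0$ is now clear. A place where $x=\infty$ and $g$ is finite becomes a finite pole, which settles $i=1$. A finite pole becomes a place above $\infty$ where the new, non-constant, function is finite. Such a function is not a polynomial, which settles $i=2$.

**Level $\nu\ge3$.** The substitution $x\mapsto x+p^{\nu-1}t$ shows that an active disc $x_0+p\mathbb Z_p$ contributes to $\widehat F(y)$ only if $y\equiv y_0:=\phi'(x_0)\pmod p$. By (2), this forces $y$ to be a unit, and at most $|u|$ discs contribute for each $y$.

Fix such a disc. Since $\phi''(x_0)$ is a unit, $\phi'$ has an inverse series $x(y)\in\mathbb Z_p[[y-y_0]]$ with $x(y_0)=x_0$. Put
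$$\phi^*(y)=\phi(x(y))-yx(y),\qquad b=\phi''(x_0)/2.$$
For fixed $y\equiv y_0\pmod p$ we have
$$\phi(x(y)+z)-y(x(y)+z)=\phi^*(y)+bz^2U(z),$$
where $U\in\mathbb Z_p[[z]]$ and $U(0)\equiv1\pmod p$. As $p$ is odd, $\sqrt U\in\mathbb Z_p[[z]]$, and $z\mapsto z\sqrt{U(z)}$ permutes $p\mathbb Z_p/p^\nu\mathbb Z_p$. The disc therefore contributes
$$c(x_0)\,e(\phi^*(y)/p^\nu)\cdot p^{-\nu/2}\sum_{t\bmod p^{\nu-1}}e(bt^2/p^{\nu-2}).$$
The normalized Gauss sum here has modulus $1$ and does not depend on $y$. Finally, $(\phi^*)'=-x(y)$, and (2) gives $x(y)^u\equiv\lambda^{-1}y^v\pmod p$ as power series. So $\widehat F$ is a sum of at most $|u|$ monomial waves of exponent $1/\mu$, in agreement with the table. ∎

## 5. Differences of local functions

### 5.1 Shifts divisible by $p$

**Lemma 5.** *Let $F$ be a wave of level $\nu$, and let $m=v_p(d)\ge1$. Then $\Delta_dF$ has period $p^{\max(1,\nu-m)}$. If $\nu-m\ge2$ and $F$ is monomial of exponent $\mu\ne1$, then $\Delta_dF$ is a monomial wave of level $\nu-m$ and exponent $\mu-1$.*

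*Proof.* We have $\Delta_dF=|c|^2e(\phi_1/p^{\nu-m})$, where
$$\phi_1(x)=p^{-m}\big(\phi(x+d)-\phi(x)\big).$$
The series $\phi^{(j)}/j!$ have integral coefficients. So, by Taylor's formula, $\phi_1$ has integral coefficients and $\phi_1\equiv(d/p^m)\phi'\pmod p$. Now apply (3) and (2). ∎

### 5.2 Shifts prime to $p$

Let $p\nmid d$. A **$d$-difference** of an irreducible sheaf $\mathcal F$ is the middle extension of an irreducible constituent of $\mathcal F_d\otimes\mathcal F^\vee$. A $d$-difference of an algebraic function with equation $P$ is an element $g_2-g_1$ of $\overline{k(x)}$, where $P(x,g_1)=P(x+d,g_2)=0$.

A **spike** of level $\nu$ is a function modulo $p^\nu$, of modulus at most $1$, supported in one residue class modulo $p$. If $H$ is a spike, then so is $\Delta_{d'}H$ for any $d'$.

**Lemma 6.** *Let $p\nmid d$. Let $F$ be the trace function of an irreducible sheaf $\mathcal F$, or a wave of level $2$ attached to $g$. Then $\Delta_dF$ is a bounded combination of spikes and of, respectively, trace functions of $d$-differences of $\mathcal F$ or waves attached to $d$-differences of $g$. All these have the level of $F$ and bounded complexity.*

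*Proof.* **Level 1.** Outside $O(1)$ points, $\Delta_dF$ is the sum of the trace functions of the arithmetically irreducible constituents of $\mathcal F_d\otimes\mathcal F^\vee$. Their ranks, numbers of singularities and breaks are bounded, so their complexities are bounded.

A constituent that is geometrically reducible has trace zero at the lisse $\mathbb F_p$-points. Indeed, $\operatorname{Gal}(k/\mathbb F_p)$ is procyclic, so by Clifford theory such a constituent is induced from a proper extension of the constant field. The other constituents are $d$-differences. By (S1), the discrepancy at the excluded points is a bounded combination of spikes.

**Level 2.** The function $\Delta_dF$ is a wave with amplitude $c(x+d)\overline{c(x)}$ and phase $\phi(x+d)-\phi(x)$. Consider
$$R(x,y)=\operatorname{Res}_t\big(P(x,t),\,P(x+d,t+y)\big).$$
This is a non-zero polynomial of bounded degree. It vanishes at $(x_0,\phi'(x_0+d)-\phi'(x_0))$ for every active disc of $\Delta_dF$. Each irreducible factor of $R$ is either of the form $x-b$ or the equation of a $d$-difference of $g$.

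Assign each active disc to one factor vanishing at its point, and split $\Delta_dF$ accordingly. The factors $x-b$ give spikes, and the other factors give the required waves. ∎

For sheaves, part (ii) of the next lemma is known; compare [FKM2], [Po, §6] and [WX, §2]. We include a short proof.

**Lemma 7.** *Let $d,d_1,d_2$ be prime to $p$.*

1. *(i) If $\mathcal F$ is not lisse on $\mathbb A^1$, then neither is any $d$-difference of $\mathcal F$. If $g$ has a finite pole, then so does every $d$-difference of $g$.*
2. *(ii) Let $T\in k[x]$ have degree at most $m$, where $0\le m\le2$. If $\mathcal L(T)$ is a $d$-difference of $\mathcal F$, then $\mathcal F\cong\mathcal L(T_1)$ with $\deg T_1\le m+1$. If $T$ is a $d$-difference of $g$, then $g$ is a polynomial of degree at most $m+1$.*
3. *(iii) Every $d_2$-difference of a $d_1$-difference of an Airy sheaf, or of $\sqrt{\lambda x}$, satisfies the condition defining $\mathcal D_1$.*

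*Proof.* (i) Let $\Pi\subset k$ be the non-empty set of finite singularities of $\mathcal F$. If $\mathcal G$ is a $d$-difference, then $\mathcal F_d$ embeds generically in $\mathcal F\otimes\mathcal G$, by semisimplicity and the irreducibility of $\mathcal F_d$. If $\mathcal G$ were lisse on $\mathbb A^1$, we would have $\Pi-d\subset\Pi$. This gives $|\Pi|\ge p$, which is impossible for large $p$.

For $g$, let $\Pi$ be the set of $b\in k$ such that $g$ is not integral over $k[x]_{(x-b)}$. It is the same for all conjugates of $g$, and $1\le|\Pi|\le\deg P$. If $g_2-g_1$ were integral over $k[x]$, we would again have $\Pi-d\subset\Pi$.

(ii) Choose $U\in k[x]$ of degree at most $m+1$ with $U(x+d)-U(x)=T(x)$.

In the sheaf case $\mathcal F_d\cong\mathcal F\otimes\mathcal L(T)$, so $\mathcal H=\mathcal F\otimes\mathcal L(-U)$ satisfies $\mathcal H_d\cong\mathcal H$. If $\mathcal H$ were Fourier, we would have $\widehat{\mathcal H}\cong\widehat{\mathcal H}\otimes\mathcal L(dx)$. Taking determinants shows that $p$ divides the rank of $\widehat{\mathcal H}$. This is impossible, since that rank is positive and bounded. Hence $\mathcal H\cong\mathcal L(bx)$ for some $b$, as required.

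In the other case, put $P_1(x,y)=P(x,y+U(x))$. The irreducible polynomials $P_1(x,y)$ and $P_1(x+d,y)$ have the common root $y=g_1-U$. They also have the same homogeneous part of top degree, so they are equal. Since $\deg P_1<p$, the polynomial $P_1$ does not involve $x$. Thus $g_1-U$ is constant.

(iii) Let $b_1,\dots,b_4$ be the elements $0,d_1,d_2,d_1+d_2$ of $\mathbb F_p$. At most one pair of these can coincide. So, after relabelling, either they are distinct, or $b_1,b_2,b_3$ are distinct and $b_4=b_3$.

Since $\mathcal A$ is self-dual, a second difference of $\mathcal A$ is a constituent of $\bigotimes_{j=1}^4\mathcal A_{b_j}$. By (S3), wild inertia at $\infty$ acts on $\mathcal A_b$ through $\chi_b$ and $\chi_b^{-1}$, where
$$\chi_b=\mathcal L\big(\kappa(x^{3/2}+\tfrac32bx^{1/2})\big).$$
If $\mathcal A_b$ were a rank-one twist of $\mathcal A_{b'}$, then $\chi_b^2=\chi_{b'}^{\pm2}$. This is false for $b\ne b'$, since $\chi_b^2\chi_{b'}^{-2}$ has break $1/2$ and $\chi_b^2\chi_{b'}^2$ has break $3/2$. So (S4) applies to the distinct translates.

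If the $b_j$ are distinct, the tensor product is irreducible, and its restriction to wild inertia contains $\chi_{b_1}\chi_{b_2}\chi_{b_3}^{-1}\chi_{b_4}^{-1}$. Otherwise its constituents are
$$\mathcal A_{b_1}\otimes\mathcal A_{b_2}\qquad\text{and}\qquad\mathcal A_{b_1}\otimes\mathcal A_{b_2}\otimes\operatorname{Sym}^2\mathcal A_{b_3}.$$
These contain $\chi_{b_1}\chi_{b_2}^{-1}$ and $\chi_{b_1}\chi_{b_2}\chi_{b_3}^{-2}$ respectively. In all three characters the term $x^{3/2}$ cancels, so the break is at most $1/2$. Each constituent has rank greater than $1$, and so is Fourier.

A second difference of $\sqrt{\lambda x}$ has the form $\sqrt\lambda\sum_{j}\pm\sqrt{x+b_j}$. By Kummer theory, the square roots belonging to distinct $b_j$ can have their signs changed independently by conjugation over $k(x)$. The sum is therefore non-constant. Embed the square roots in $k((x^{-1/2}))$ so that $\sqrt{x+b}=x^{1/2}+O(x^{-1/2})$. The sum is then conjugate to $\sqrt\lambda$ times one of
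$$\sqrt{x+b_1}+\sqrt{x+b_2}-\sqrt{x+b_3}-\sqrt{x+b_4},\qquad\sqrt{x+b_1}-\sqrt{x+b_2}.$$
Both are $O(x^{-1/2})$, which gives the required place above $\infty$. ∎

### 5.3 Two shifts adapted to an admissible factorization

**Lemma 8.** *Let $F\in\mathcal C_i$ have level $\nu$, where $1\le i\le3$. Suppose that $(v_p(r_1),v_p(r_2),f)$ is a triple of type I, II or III with sum $\nu$. Let $h_1\ge1$. Then $\Delta_{h_1r_1}F$ is a bounded combination of bounded functions $H$ with the following property.*

*For any $h_2\ge1$, put $w=v_p(h_1h_2)$ and $G=\Delta_{h_2r_2}H$. Then one of the following holds, with bounded complexities.*

- *(a) $w\le f-2$, and $G$ is a member of $\mathcal D_i$ of level $f-w$.*
- *(b) $f\le2$, and $G$ is a bounded combination of spikes and members of $\mathcal D_i$, all of level $f$.*
- *(c) $f\le2w$, and $G$ is a bounded function of period $p^f$.*

*Proof.* Put $d_j=h_jr_j$. Let $\mu\in\{1/2,-2/3,-3/8\}$ be the exponent of $\mathcal C_i$. The exponent of $\mathcal D_i$ is $\mu-2$.

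**Type I.** Here $f=\nu\le2$. If $p\mid h_1$, take $H=\Delta_{d_1}F$. Otherwise take the decomposition of Lemma 6. If $w\ge1$, then (c) holds. If $w=0$, a second application of Lemma 6 expresses $G$ in terms of spikes and second differences. The latter lie in $\mathcal D_i$: use Lemma 7(iii) for $i=1$, Lemma 7(i) twice for $i=2$, and Lemma 7(ii) twice for $i=3$. So (b) holds.

**Type II.** Here $f=2$. Take $H=\Delta_{d_1}F$. The two difference operators commute, so we may suppose that $v_p(r_1)=\nu-2$ and $p\nmid r_2$. By Lemma 5, $\Delta_{d_1}F$ has period $p^2$, so (c) holds if $w\ge1$.

If $w=0$, then $\Delta_{d_1}F$ is a monomial wave of level $2$ and exponent $\mu-1<0$. It is thus attached to an algebraic function which has a finite pole and is finite at every place above $\infty$. Every $d_2$-difference of this function has the same two properties, the first by Lemma 7(i). It therefore meets the conditions for each of $\mathcal D_1,\mathcal D_2,\mathcal D_3$, and Lemma 6 gives (b).

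**Type III.** Take $H=\Delta_{d_1}F$. Both shifts are divisible by $p$, and $\nu-v_p(d_1d_2)=f-w$. If $f-w\ge2$, two applications of Lemma 5 give (a). Otherwise $G$ has period $p$ and $w\ge f-1\ge f/2$, so (c) holds. ∎

## 6. The iteration

We shall start from members of $\mathcal D_0$ of absolutely bounded complexity, and apply Lemmas 4 and 8 along the finite chain
$$\mathcal D_0\to\mathcal C_1\to\mathcal D_1\to\mathcal C_2\to\mathcal D_2\to\mathcal C_3\to\mathcal D_3\to\mathcal C_4.$$
Fix, in this order, an absolute complexity bound for each class, large enough to accommodate the output of the preceding step. Then fix an absolute constant $p_0$ such that all the local results apply for $p>p_0$.

A function has *class $\mathcal C_i$ and modulus $Q$* if it is a product $\prod_{p^\nu\|Q}F_p$, where $F_p\in\mathcal C_i$ has level $\nu$, $p>p_0$ and $p^\nu\le N^\delta$. We use the same language for $\mathcal D_i$.

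Write $A\lesssim B$ if $A\ll_\delta N^{C\delta}B$ with $C$ absolute. For $Q\le N^{3/2}$, the quantities $\log2Q$, $\tau(Q)$ and $O(1)^{\omega(Q)}$ are all $\lesssim1$. In particular, multiplying out bounded combinations over the primes dividing $Q$ costs a factor $\lesssim1$.

Define parameters as powers of $N^{1/238}$, with the following exponents.

| $i$ | $Q_i$ | $X_i$ | $R_i$ | $R_i'$ |
|---|---|---|---|---|
| 1 | 357 | 119 | 101 | 83 |
| 2 | 173 | 54 | 47 | 40 |
| 3 | 86 | 32 | 26 | 20 |
| 4 | 40 | 8 | 8 | |

Thus $Q_1=N^{3/2}$ and $X_1=N^{1/2}$. For $i=1,2,3$ we have
$$Q_i=R_iR_i'Q_{i+1},\qquad X_iX_{i+1}=Q_{i+1},\qquad X_iR_i'=R_i^2,\qquad X_iR_{i+1}=R_i'^{\,2}.\tag{4}$$
With $\sigma_i=\log Q_{i+1}/\log Q_i$, we also have
$$\sigma_i\le\tfrac12,\qquad R_i,R_i'\ge Q_{i+1}^{1/3},\qquad X_i/R_i'\le R_i^{\sigma_i}.\tag{5}$$
The last inequality amounts to $36\le101\cdot\frac{173}{357}$, $14\le47\cdot\frac{86}{173}$ and $12\le26\cdot\frac{40}{86}$.

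**Proposition 9.** *The following statements hold for $1\le i\le4$.*

$(\mathrm A_i)$ *If $F$ has class $\mathcal C_i$ and modulus $Q\le Q_i$, and $1\le X\le\min(X_i,Q)$, then*
$$\|F\|_X\lesssim(XR_i)^{1/2}.$$

$(\mathrm B_i)$ *If $G$ has class $\mathcal D_{i-1}$ and modulus $Q\le Q_i$, and $X\ge\max(1,Q/X_i)$, then*
$$\|G\|_X\lesssim XQ^{-1/2}+(XR_i)^{1/2}.$$

*Proof.* Statement $(\mathrm A_4)$ is trivial, since $X_4=R_4$.

**$(\mathrm A_i)$ implies $(\mathrm B_i)$.** Apply Lemma 2. If $Q\le X$, then $Y=1$, and $|\widehat G|\lesssim1$ gives the first term. Otherwise $Y=Q/X\le\min(X_i,Q)$. By (1) and Lemma 4, $\widehat G$ is a combination of functions of class $\mathcal C_i$ and modulus $Q$, with coefficients of total size $\lesssim1$. So $(\mathrm A_i)$ gives
$$\|G\|_X\lesssim XQ^{-1/2}(QR_i/X)^{1/2}=(XR_i)^{1/2}.$$

**$(\mathrm B_{i+1})$ implies $(\mathrm A_i)$, for $i\le3$.** Lemmas 2 and 4 give $\|F\|_X\lesssim\min(X,Q^{1/2})$. This suffices if $Q\le R_i^2$, so assume that $Q>R_i^2$.

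*Step 1: factorization.* Apply Lemma 3 with
$$(\rho_1,\rho_2,\sigma)=\frac{(\log R_i,\ \log R_i',\ \log Q_{i+1})}{\log Q_i}.$$
Its hypotheses hold by (4) and (5). We obtain an admissible factorization $Q=r_1r_2s$ with
$$r_1\lesssim R_i,\qquad r_2\le R_i',\qquad R_i^{2\sigma_i}\lesssim s\le Q_{i+1}.\tag{6}$$
By admissibility, $F=V_1V_2\prod_{p\mid s}F_p$, where $V_j$ has period $r_j$ and $|V_j|\lesssim1$.

*Step 2: differencing.* Lemma 1 and Cauchy's inequality give
$$\|F\|_X^4\lesssim r_1^2X^2+r_1X\sum_{1\le h_1\le X/r_1}\Big\|\Delta_{h_1r_1}V_2\cdot\prod_{p\mid s}\Delta_{h_1r_1}F_p\Big\|_X^2.$$
For each $h_1$, decompose every $\Delta_{h_1r_1}F_p$ by Lemma 8, multiply out, and use the triangle inequality. The function $\Delta_{h_1r_1}V_2$ has period $r_2$, so Lemma 1 applies to each resulting term. We obtain
$$\|F\|_X^4\lesssim r_1^2X^2+r_2X^3+r_1r_2X\sum_{1\le h_1\le X/r_1}\ \sum_{1\le h_2\le X/r_2}\max_G\|G\|_{X_i}.\tag{7}$$
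Here $G$ runs over the products $\prod_{p\mid s}\Delta_{h_2r_2}H_p$ supplied by Lemma 8, and we have used $\|G\|_X\le\|G\|_{X_i}$.

*Step 3: the differenced sums.* We claim that
$$\|G\|_{X_i}\lesssim(h_1h_2,s)\,R_i'.\tag{8}$$
After multiplying out the combinations in Lemma 8(b), we may suppose that the factor of $G$ at each $p^f\|s$ is of one of the four kinds below. Write $w=v_p(h_1h_2)$, and define $M_p,W_p,E_p$ as shown.

| Factor at $p$ | $M_p$ | $W_p$ | $E_p$ |
|---|---|---|---|
| in $\mathcal D_i$, level $f-w$, from (a) | $p^w$ | $1$ | $1$ |
| in $\mathcal D_i$, level $f$, from (b) | $1$ | $1$ | $1$ |
| a spike, with $f\le2$, from (b) | $p^f$ | $p^f$ | $p$ |
| of period $p^f$, with $f\le2w$, from (c) | $p^f$ | $p^f$ | $1$ |

Let $M,W,E$ be the products of these over $p\mid s$. In every row $M_p^{1/2}/E_p\le p^{\min(w,f)}$. Hence
$$M^{1/2}/E\le(h_1h_2,s).\tag{9}$$
We have $G=JG_1$, where $G_1$ has class $\mathcal D_i$ and modulus $s/M$. The function $J$ has period $W$, satisfies $|J|\lesssim1$, and is supported in one class modulo $E$. Also $E\mid W\mid M$ and $(W,s/M)=1$.

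Suppose first that $M>X_i$. Then trivially
$$\|G\|_{X_i}\lesssim1+X_i/E\le1+X_i^{1/2}M^{1/2}/E.$$
This proves (8), by (9) and the inequality $X_i^{1/2}\le R_i'$.

Now suppose that $M\le X_i$. The support of $J$ lies in $W/E$ classes modulo $W$. Each has a representative $n_0$ divisible by $s/M$, and then
$$G(n_0+Wn)=J(n_0)G_2(n),\qquad G_2(n):=G_1(Wn).$$
The function $G_2$ also has class $\mathcal D_i$ and modulus $s/M$. Cut the range of $n$ into $O(M/W)$ intervals, each containing at most $X_i/M$ integers. Since $s/X_i\le X_{i+1}$, we may apply $(\mathrm B_{i+1})$ to get
$$\|G\|_{X_i}\lesssim\frac ME\,\|G_2\|_{X_i/M}\lesssim\frac{M^{1/2}}E\Big(X_is^{-1/2}+(X_iR_{i+1})^{1/2}\Big).$$
The first term in the bracket is $\lesssim X_iR_i^{-\sigma_i}\le R_i'$, by (6) and (5). The second equals $R_i'$, by (4). With (9), this proves (8).

*Step 4: summation.* We have $(h_1h_2,s)\le(h_1,s)(h_2,s)$, and $\sum_{1\le h\le L}(h,s)\le L\tau(s)$ for every $L>0$. So (6), (7) and (8) give
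$$\|F\|_X^4\lesssim R_i^2X^2+R_i'X^3\le2R_i^2X^2,$$
because $XR_i'\le X_iR_i'=R_i^2$. This is $(\mathrm A_i)$. The proposition follows by descending induction. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** The part $q_0$ of $q$ composed of primes $p\le p_0$ is at most $N^{p_0\delta}$. Split off the factor of $e(an^3/q)$ of period $q_0$ by the Chinese remainder theorem, and expand it in additive characters. This only changes $\gamma$, at a cost $\lesssim1$. We may therefore assume that all prime factors of $q$ exceed $p_0$.

For each $p^\nu\|q$, let $m_p\ge0$ be the least integer with $\nu-3m_p\le1$. Note that $m_p\le\nu$. Partition the integers $n$ according to the value of
$$t=\prod_{p\mid q}p^{j_p},\qquad j_p=\min(v_p(n),m_p).$$
There are at most $\tau(q)$ values of $t$. Fix one, and write $n=tx$. The factor at $p$, including the condition on $v_p(n)$, is as follows, for some unit $a_p$:

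- if $j_p<m_p$, it is $1_{p\nmid x}\,e(a_px^3/p^{\nu-3j_p})$, where $\nu-3j_p\ge2$;
- if $j_p=m_p$ and $\nu-3m_p=1$, it is $e(a_px^3/p)$;
- otherwise it is $1$.

The product is a function of class $\mathcal D_0$ whose modulus $Q=\prod p^{\max(0,\nu-3j_p)}$ satisfies $q/t^3\le Q\le q/t$.

If $t>N$, the sum over $x$ has at most one term. Otherwise $x$ runs over at most $X=2N/t$ consecutive integers, and $Q/X\le q/N\le X_1$. By $(\mathrm B_1)$, the sum is
$$\lesssim\frac N{tQ^{1/2}}+(NR_1)^{1/2}\le Nq^{-1/3}+N^{339/476}.$$
Here we used $tQ^{1/2}\ge tQ^{1/3}\ge q^{1/3}$ and $NR_1=N^{339/238}$. Sum over $t$, and take $\delta$ small in terms of $\varepsilon$. ∎

The last ingredient is Heath-Brown's approximation theorem [HB1, Theorem 3], with the refinement to prime powers that he mentions after its statement. We include a proof.

**Lemma 10.** *Let $\alpha$ be a real quadratic irrational and let $\delta>0$. For all large $N$ there is a reduced fraction $a/q$ with*
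$$N^{3/2}\ll_{\alpha,\delta}q\le N^{3/2},\qquad|\alpha-a/q|\ll_{\alpha,\delta}N^{-3},$$
*such that every prime power dividing $q$ is at most $N^\delta$.*

*Proof.* Implied constants may depend on $\alpha$ and $\delta$. Write $\alpha=(u+v\sqrt d)/w$ with integers $u$, $v\ne0$, $w\ge1$ and a non-square $d\ge2$. Let $\eta>1$ be a unit of norm $1$ in $\mathbb Z[\sqrt d]$, and write $\eta^n=x_n+y_n\sqrt d$. Then $y_n\asymp\eta^n$ and $|\sqrt d-x_n/y_n|\le y_n^{-2}$.

Fix $m\ge2$ with $(1+\varphi(m))/m\le\delta/2$. Take the largest $n=ml$ with $wy_n\le N^{3/2}$, so that $y_n\asymp N^{3/2}$. Let $a/q$ be $(uy_n+vx_n)/(wy_n)$ in lowest terms. Since $(x_n,y_n)=1$, the cancelled factor divides $vw$. This gives the two displayed estimates.

Put $\theta=\eta^l$ and $t=\theta+\theta^{-1}\in\mathbb Z$. For $j>1$, define $\Psi_j\in\mathbb Z[X]$ by
$$\Psi_j(z+z^{-1})=z^{-\varphi(j)}\Phi_j(z^2),$$
where $\Phi_j$ is the $j$-th cyclotomic polynomial. Then
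$$y_n=y_l\prod_{j\mid m,\ j>1}\Psi_j(t).$$
The polynomials $\Psi_j$ are pairwise coprime. Their values therefore have pairwise greatest common divisors dividing fixed non-zero resultants. Hence any prime power dividing $wy_n$ is
$$\ll y_l\max_j|\Psi_j(t)|\ll\theta^{1+\varphi(m)}\ll N^{3\delta/4},$$
which is at most $N^\delta$ for large $N$. ∎

**Proof of Theorem 1.** Take $\delta$ from Theorem 2 and $a/q$ from Lemma 10. By partial summation,
$$\sum_{n\le N}e(\alpha n^3+\gamma n)\ll\Big(1+N^3\Big|\alpha-\frac aq\Big|\Big)\max_{N'\le N}\Big|\sum_{n\le N'}e\Big(\frac{an^3}q+\gamma n\Big)\Big|.$$
By Theorem 2, the right-hand side is $\ll_{\alpha,\varepsilon}N^\varepsilon(N^{1/2}+N^{339/476})$. ∎
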